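\documentclass{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\half}{\tfrac12}
\newcommand{\bs}{\overline{\sigma}}
\newcommand{\bt}{\overline{\tau}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\erfc}{erfc}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{coro}{Corollary}

\title{On the periods of motives with non-abelian complex multiplication
and the central values of Selberg zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

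\begin{document}
\maketitle

\begin{abstract}
We prove a formula of Chowla-Selberg type for every period of every
eigendifferential on an abelian variety with complex multiplication. There is
no hypothesis on the Galois group of the CM field, and no average is taken.
The values of the $\Gamma$-function, which serve for abelian fields, are
replaced by the values at $s=1/2$ of twisted Selberg zeta functions of
arithmetic Fuchsian groups. The exponents are read off from the Hodge type, as
in the conjecture of Gross-Deligne. It follows that certain quotients of these
central values are transcendental. The proof applies the arithmetic fixed point
formula of K\"ohler and Roessler to a vector bundle without cohomology on a
finite cover of a Shimura curve.
\end{abstract}

\section{Introduction}

Let $K$ be a CM field and let $A$ be an abelian variety over $\Qb\subset\C$.
Let $H\subset H^k(A(\C),\Q)$ be a Hodge substructure on which $K$ acts, with
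$\dim_KH=1$. Then
\[
H\otimes\C=\bigoplus_{\sigma\in\Hom(K,\C)}H_\sigma ,
\]
where $H_\sigma$ is a line, of Hodge type $(n_\sigma,k-n_\sigma)$ say. This
line contains a non-zero de Rham class defined over $\Qb$ (see \S\ref{inv}).
The non-zero periods of that class define an element $P_\sigma(H)$ of the
uniquely divisible group $\C^\times/\Qb^\times$. We write $\sim$ for equality
in this group. If $A$ has CM type $(K,\Phi)$ and $H=H^1(A(\C),\Q)$, we write
$P_\sigma(\Phi)$ for $P_\sigma(H)$.

When $K$ is abelian over $\Q$, the number $P_\sigma(H)$ is a product of
rational powers of values of the $\Gamma$-function at rational arguments, with
exponents determined by the $n_\tau$. This is the outcome of work of
Chowla-Selberg, Gross, Anderson and Deligne \cite{CS,Gross,Anderson,De2}.
Maillot and Roessler \cite{MR} distinguish two directions in which one would
like to go further. The first, which they call motivic, is to replace $A$ by an
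arbitrary variety; this is the conjecture of Gross-Deligne. The second, which
they call arithmetic and leave open, is to remove the hypothesis on $K$. This
text is about the second.

\medskip
\noindent{\bf Problem.} {\it For an arbitrary CM field $K$, find the special
values which take the place of the values of the $\Gamma$-function in the
formula for $P_\sigma(H)$.}
\medskip

Conjecture A of \cite{MR} proposes the logarithmic derivatives of Artin
$L$-functions at $0$. We shall see in \S\ref{conj} that, for a non-abelian
field, these do not determine the periods one at a time. Our answer uses
Selberg zeta functions.

Suppose that $[K:\Q]\geqslant4$ and fix $\tau\in\Hom(K,\C)$. For a CM type
$\Phi$ containing $\tau$, let $\Phi_\tau$ be the type obtained by replacing
$\tau$ by $\bt$. For $\sigma\neq\tau,\bt$, Shimura's period symbol
\cite[\S32]{Shimura} is characterized by
\begin{equation}\label{defp}
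p_K(\sigma,\tau)^2\sim P_\sigma(\Phi)/P_\sigma(\Phi_\tau),
\end{equation}
where $\Phi$ is any CM type containing $\sigma$ and $\tau$. These symbols are
the building blocks of the periods $P_\sigma(H)$.

Choose a totally real element $b\in\OK$ which is negative at $\tau$ and
positive at every embedding other than $\tau,\bt$. Let $h$ be the hermitian
form $x_1\overline y_1+bx_2\overline y_2$ on $K^2$ and put
\[
G=\{\gamma\in{\rm GL}_2(\OK)\ :\ \gamma\text{ preserves }h,\quad
\gamma\equiv\diag(\pm1,1)\bmod 3\}.
\]
Through $\tau$, this is a cocompact Fuchsian group. Through any
$\sigma\neq\tau,\bt$, it has a unitary representation of dimension two. An
element $\gamma$ is hyperbolic if $|\tau(\tr\gamma)|>2$. In that case we write
\[
\tau(\tr\gamma)=u(\gamma)\bigl(N(\gamma)^{1/2}+N(\gamma)^{-1/2}\bigr),
\qquad |u(\gamma)|=1,\quad N(\gamma)>1 .
\]
Let $\Lambda\subset G$ be a subgroup of finite index which contains an element
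of order two, and let $\chi:\Lambda\to\C^\times$ be a character of finite
order. For $\sigma\neq\tau,\bt$, consider the Selberg zeta function
\[
Z_\tau(s,\sigma)=\prod_{[\gamma]}\ \prod_{m\geqslant0}
\det\bigl(1-\chi(\gamma)u(\gamma)\,\sigma(\gamma)\,N(\gamma)^{-s-m}\bigr),
\]
where $[\gamma]$ runs over the primitive hyperbolic conjugacy classes of
$\Lambda$. The product converges for $\Re(s)>1$. It has a meromorphic
continuation, whose value at $s=1/2$ is a non-negative real number. Finally,
let $\nu\in\Z$ be the sum of the $\chi(\gamma)$ over the conjugacy classes of
elements of order two of $\Lambda$.

\begin{thm1}
{\rm(i)} Let $\sigma\neq\tau,\bt$. If $Z_\tau(\half,\sigma)$ and
$Z_\tau(\half,\bs)$ do not vanish, then
\[
\frac{Z_\tau(\half,\bs)}{Z_\tau(\half,\sigma)}\sim p_K(\sigma,\tau)^{2\nu}.
\]
{\rm(ii)} One can choose $\Lambda$ of index two in $G$, and $\chi$, in such a
way that $\nu=4$ and $Z_\tau(\half,\sigma)\neq0$ for all $\sigma\neq\tau,\bt$.
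\end{thm1}

Now make such a choice for each $\tau$. Enlarging $K$ does not change the
periods (Lemma \ref{hom}), so there is no loss in supposing that $K$ contains a
square root $\mathbf i$ of $-1$ and has degree at least four.

\begin{thm2}
Let $K$ be any such CM field, let $H$ be as above and let
$\sigma\in\Hom(K,\C)$. Then
\[
P_\sigma(H)\sim\pi^{k/2}
\left(\frac{\Gamma(1/4)}{\Gamma(3/4)}\right)^{2n_\sigma-k}
\prod_{\substack{\tau\neq\sigma\\ \tau(\mathbf i)=\sigma(\mathbf i)}}
\left(\frac{Z_\tau(\half,\bs)}{Z_\tau(\half,\sigma)}\right)^{(n_\tau-n_\sigma)/4}.
\]
\end{thm2}

This is a formula for the period itself, and not only for its absolute value.
Read in the other direction, Theorem 1 gives information on Selberg zeta
functions.

\begin{coro}
Let $\Lambda$ and $\chi$ be as in Theorem 1 {\rm(ii)}. Then
$Z_\tau(\half,\bs)/Z_\tau(\half,\sigma)$ is transcendental for all
$\sigma\neq\tau,\bt$. If $K$ is abelian over $\Q$, it is an algebraic multiple
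of a product of rational powers of values of the $\Gamma$-function at rational
arguments.
\end{coro}

As in \cite{MR}, the main tool is the arithmetic fixed point formula of
\cite{KR}, but its terms exchange their roles. In \cite{MR} the periods come
from the cohomology, the analytic torsion is zero, and the $R$-genus supplies
the special values. The CM field is generated by the eigenvalues of the
automorphism, which forces it to be cyclotomic. Here the automorphism is an
involution of a curve, and $K$ is the field of complex multiplication of its
{\it fixed points}, on which there is no restriction. The cohomology is zero,
the $R$-genus drops out, the periods come from the fixed points, and the
torsion supplies the special values. One has to make the cohomology vanish
without losing the contribution of the fixed points. We do this by reducing
their number to four, at which stage a stability argument applies.

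Let us compare this with earlier work. Colmez \cite{Colmez} conjectured a
formula for the Faltings height of a CM abelian variety, and its average over
the CM types was proved in \cite{AGHM,YZ}. The height is a sum over all the
eigendifferentials and all the conjugates of the variety, so these statements
do not separate the periods. Yoshida \cite{Yoshida} conjectured a formula for
the individual symbols $p_K(\sigma,\tau)$ in terms of multiple gamma functions.
CM periods also occur in the values of modular forms at CM points and in
critical values of Hecke $L$-functions \cite[\S32]{Shimura}; those results
generalize the modular side of the Chowla-Selberg formula. The results of
Fres\'an \cite{Fresan} and of Kahn-Otsubo \cite{KO} on the conjecture of
Gross-Deligne concern abelian coefficient fields. We know of no earlier proved
counterpart of the $\Gamma$-side for all the periods of a general CM field.

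Several ideas used below are borrowed. The families of abelian varieties of
\S\ref{scheme} are those with which Shimura and Deligne compare the periods of
different CM types. The relation between determinants of Laplacians and Selberg
zeta functions is that of D'Hoker-Phong \cite{DP} and Sarnak \cite{Sarnak}. The
closest precedent is the work of Freixas i Montplet and von Pippich \cite{FP},
who use an arithmetic Riemann-Roch theorem to evaluate the derivative at $1$ of
the Selberg zeta function of ${\rm PSL}_2(\Z)$; the two elliptic points
contribute the heights of CM elliptic curves.

Our results have the following limits. The algebraic factor is not determined.
The character $\chi$ is obtained by a density argument, and we do not claim
that its kernel is a congruence subgroup. We prove neither Yoshida's conjecture
nor the conjecture of Gross-Deligne for arbitrary varieties.

\section{Preliminaries}

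\subsection{Invariance properties of the periods}\label{inv}

Let $I$ be the group of functions $n:\Hom(K,\C)\to\Z$ such that
$n_\tau+n_{\bt}$ does not depend on $\tau$. It is generated by the
characteristic functions $1_\Phi$ of the CM types. We write $\mathbf 1$ for the
constant function $1$.

\begin{lemma}\label{hom}
Let $\sigma\in\Hom(K,\C)$.

{\rm(i)} There is a homomorphism $P_\sigma:I\to\C^\times/\Qb^\times$ such that
$P_\sigma(H)=P_\sigma(n)$ for every $H$ of type $n$ as in the Introduction. One
has $P_\sigma(\mathbf 1)\sim\pi$.

{\rm(ii)} If $K'\supset K$ is a CM field and $\sigma'$ extends $\sigma$, then
$P_{\sigma'}(H\otimes_KK')\sim P_\sigma(H)$.

{\rm(iii)} If $\sigma\in\Phi$, then $P_\sigma(\Phi)\sim|P_\sigma(\Phi)|$.
\end{lemma}

\begin{proof}
By Deligne's theorem \cite[Prop.~2.9 and Th.~2.11]{De2}, the de Rham component
of a Hodge cycle on an abelian variety over $\Qb$ is defined over $\Qb$. Hence
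every object of the tannakian category of Hodge structures generated by these
varieties carries a de Rham $\Qb$-structure, compatible with morphisms and
tensor products. In particular the lines $H_\sigma$ are defined over $\Qb$.

A Hodge structure of dimension one over $K$ is determined up to isomorphism by
its type $n$. The tensor product over $K$ adds the types and multiplies the
periods, and $\mathbf 1$ is the type of $K\otimes\Q(-1)$. This proves (i).

For (ii), note that $H\otimes_KK'$ is a sum of copies of $H$, so that it occurs
in the cohomology of a power of $A$. The natural isomorphism
$H_\sigma\simeq(H\otimes_KK')_{\sigma'}$ respects the Betti and the de Rham
$\Qb$-structures.

For (iii), let $B$ have type $\Phi$, and let $a\in K$ act on the complex
conjugate variety $\overline B$ by the conjugate of the endomorphism
$\overline a$. Then $\overline B$ has type $\Phi$, and the conjugate of a
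$\sigma$-eigenform is a $\sigma$-eigenform. Thus
$\overline{P_\sigma(\Phi)}\sim P_\sigma(\Phi)$, and
$P_\sigma(\Phi)^2\sim|P_\sigma(\Phi)|^2$.
\end{proof}

Part (i) shows in particular that the right side of (\ref{defp}) does not
depend on $\Phi$.

\subsection{The arithmetic fixed point formula for an involution}

Let $X$ be a smooth projective connected curve over $\Qb$, let $w\neq1$ be an
involution of $X$, and let $E$ be a $w$-equivariant vector bundle on $X$. Endow
$X(\C)$ and $E_\C$ with invariant hermitian metrics. Let $\square$ be the
Dolbeault Laplacian on the $E$-valued forms of type $(0,1)$, and let
$\zeta_w(s)$ be the trace of $w\,\square^{-s}$ on the orthogonal complement of
its kernel. The equivariant analytic torsion is $T_w(E)=\zeta_w'(0)$.

Choose a number field $k_0\subset\Qb$, containing $\sqrt{-1}$, over which $X$,
$w$, $E$ and the fixed points of $w$ are defined. We view it as an arithmetic
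ring by means of the given embedding in $\C$ and its conjugate, and we
transport the metrics to the second embedding by conjugation. The ring
$\widehat K_0^{\mu_2}(k_0)$ of \cite[Sec.~4]{KR} is generated by the hermitian
$k_0$-vector spaces $\overline V$ with an isometric involution $w$, and by the
additive group of complex numbers $\eta$. The relations express the defect of
additivity in an exact sequence by its Bott-Chern class. For instance, if $w$
acts on a line $V$ by the sign $\epsilon$, then
\begin{equation}\label{BC}
(V,\|\cdot\|')-(V,\|\cdot\|)=-\epsilon\log\bigl(\|\cdot\|'^{\,2}/\|\cdot\|^2\bigr).
\end{equation}
The product is given by the tensor product and by the rules
$\overline V\cdot\eta=\tr(w|V)\eta$ and $\eta\cdot\eta'=0$. Let $\rm sgn$ be
the class of $k_0$ with the trivial metric and $w=-1$. In our situation, the
theorem of K\"ohler and Roessler (\cite[Th.~4.4]{KR}, recalled in
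\cite[\S2.2]{MR}) reads as follows.

\begin{theor}\label{KRth}
After inverting $1-{\rm sgn}$, one has
\[
\overline{H^0(X,E)}-\overline{H^1(X,E)}-T_w(E)=
\sum_{w(x)=x}\bigl((1-\overline\Omega_x)(1+R_x)\bigr)^{-1}\cdot\overline E_x ,
\]
where $\overline\Omega_x$ is the cotangent line at $x$ and $R_x$ is a complex
number, the value of the equivariant $R$-genus on the tangent line.
\end{theor}

Let $\mathcal N=\log|\Qb^\times|$. This is a $\Q$-vector subspace of $\R$.

\begin{prop}\label{fix}
Suppose that $H^0(X,E)=H^1(X,E)=0$. Suppose also that at each fixed point $x$
the $\Qb$-vector space $E_x$ has a basis $e_x^+,e_x^-$ with
$we_x^\pm=\pm e_x^\pm$. Then
\[
T_w(E)\equiv\sum_{w(x)=x}\log\frac{\|e_x^+\|}{\|e_x^-\|}\pmod{\mathcal N}.
\]
\end{prop}

\begin{proof}
Make $\Q\oplus\C/\mathcal N$ into a ring in which the second summand is an
ideal of square zero. Send $\eta$ to $(0,\eta)$ and $\overline V$ to
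\[
\bigl(\tr(w|V),\ -\log\|s^+\|^2+\log\|s^-\|^2\bigr),
\]
where $s^\pm$ generates the determinant of the $\pm1$-eigenspace of $V$. This
is the equivariant arithmetic Chern character, normalized in accordance with
(\ref{BC}); compare \cite[\S2.4]{MR}. It is a ring homomorphism. It sends
$1-{\rm sgn}$ to the unit $(2,0)$, so it can be applied to Theorem \ref{KRth}.

The left side goes to $(0,-T_w(E))$. The class $\overline E_x$ goes to
$(0,-2\log(\|e_x^+\|/\|e_x^-\|))$. The class $(1-\overline\Omega_x)(1+R_x)$
goes to an element whose first component is $2$. Since the first component of
the image of $\overline E_x$ is zero, the term indexed by $x$ goes to
$(0,-\log(\|e_x^+\|/\|e_x^-\|))$.
\end{proof}

\subsection{The equivariant analytic torsion in weight one}\label{tors}

We return to the group $G$. For $\rho\in\Hom(K,\C)$ put
$d_\rho=\diag(1,|\rho(b)|^{1/2})$ and
$\gamma^\rho=d_\rho\,\rho(\gamma)\,d_\rho^{-1}$. Then
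$\gamma^\tau\in{\rm U}(1,1)$, and $\gamma^\sigma\in{\rm U}(2)$ for
$\sigma\neq\tau,\bt$. The group $G$ acts on the unit disc $\D$, with a factor
of automorphy $j$, by the rule
\[
\gamma^\tau\binom z1=j(\gamma,z)\binom{\gamma z}1 .
\]
The form $h$ is definite at one place at least, hence anisotropic. The action
is therefore properly discontinuous and cocompact.

The determinant of an element of $G$ is an algebraic integer all of whose
conjugates have modulus one, hence a root of unity. It is congruent to $\pm1$
modulo $3$, hence equal to $\pm1$. In the same way, the only scalar matrix in
$G$ is $1$, so that $G$ acts faithfully on $\D$. The kernel $G_0$ of the
determinant is the principal congruence subgroup of level $3$, which is torsion
free. Thus every non-trivial element of finite order of $G$ has order two,
determinant $-1$ and trace $0$. Notice also that the representation
$\gamma\mapsto\gamma^{\bs}$ is dual to $\gamma\mapsto\gamma^\sigma$, and is
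therefore isomorphic to $\gamma\mapsto\det(\gamma)\gamma^\sigma$.

Let $\Lambda$ and $\chi$ be as in the Introduction, and put
\[
\Lambda_0=\Lambda\cap G_0,\qquad X=\Lambda_0\backslash\D,\qquad
Y=\Lambda\backslash\D .
\]
The map $q:X\to Y$ is a double cover of compact Riemann surfaces. Let $w$ be
its involution. The fixed points of $w$ correspond bijectively to the conjugacy
classes of elements of order two in $\Lambda$. We give $X$ the hyperbolic
metric.

For $\sigma\neq\tau,\bt$, let $\mathcal A_\sigma$ be the space of smooth
functions $f:\D\to\C^2$ such that
\begin{equation}\label{aut}
f(\gamma z)=j(\gamma,z)\,\chi(\gamma)\,\gamma^\sigma f(z)
\end{equation}
for all $\gamma\in\Lambda$. The functions which satisfy (\ref{aut}) for
$\gamma\in\Lambda_0$ are the sections of a holomorphic bundle
$E=E(\sigma,\chi)$ of rank two on $X$, with the metric
$\|f\|^2=(1-|z|^2)|f|^2$. The same rule for $\gamma\notin\Lambda_0$ makes $E$
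a $w$-equivariant bundle. Its invariant sections form $\mathcal A_\sigma$. By
the last remark on $\gamma^{\bs}$, its anti-invariant sections form a space
isomorphic to $\mathcal A_{\bs}$. On $\Lambda_0$ the factor $j^2$ defines the
canonical bundle. Hence $E$ has slope $g_X-1$, where $g_X$ is the genus, and
$h^0(E)=h^1(E)$.

\begin{lemma}\label{selberg}
The number $Z_\tau(\half,\sigma)$ is real and non-negative. It is zero if and
only if $\mathcal A_\sigma$ contains a non-zero holomorphic function.
Consequently $H^0(X,E)=H^1(X,E)=0$ if and only if
$Z_\tau(\half,\sigma)Z_\tau(\half,\bs)\neq0$. In that case
\[
T_w(E)=\log\frac{Z_\tau(\half,\bs)}{Z_\tau(\half,\sigma)} .
\]
\end{lemma}

\begin{proof}
Let $\widetilde\Lambda\subset{\rm SU}(1,1)\simeq{\rm SL}_2(\R)$ be the inverse
image of the group of automorphisms of $\D$ defined by $\Lambda$. An element of
$\widetilde\Lambda$ can be written uniquely as $u^{-1}\gamma^\tau$ with
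$\gamma\in\Lambda$ and $|u|=1$. The rule
$u^{-1}\gamma^\tau\mapsto u\chi(\gamma)\gamma^\sigma$ is a unitary
representation of $\widetilde\Lambda$ which sends $-1$ to $-1$, and
$\mathcal A_\sigma$ is the space of forms of weight one with this multiplier.
If $\gamma$ is hyperbolic, its lift of positive trace is obtained for
$u=u(\gamma)$. Thus $Z_\tau(s,\sigma)$ is the usual Selberg zeta function of
this multiplier, whose meromorphic continuation is proved in
\cite[Ch.~3]{Fischer}.

Let $\square_\sigma$ be the Maass Laplacian of weight one, minus $1/4$, acting
on $\mathcal A_\sigma$. It is a positive constant multiple of
$\overline\partial{}^*\overline\partial$, so its kernel consists of the
holomorphic functions. We apply the Selberg trace formula
(\cite[Ch.~9]{Hejhal}, \cite[Ch.~4]{Fischer}) to the function
$r\mapsto e^{-tr^2}$. Each elliptic term is a multiple of the trace of the
multiplier at an elliptic element, and these traces are zero. What remains is
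\begin{equation}\label{trace}
\Tr e^{-t\square_\sigma}=
\frac{{\rm vol}(Y)}{2\pi}\int_\R e^{-tr^2}r\coth(\pi r)\,dr+\theta_\sigma(t),
\end{equation}
with
\[
\theta_\sigma(t)=\sum_{[\gamma]}\frac{\ell(\gamma)}{m(\gamma)}\cdot
\frac{\chi(\gamma)u(\gamma)\sigma(\tr\gamma)}{2\sinh(\ell(\gamma)/2)}\cdot
\frac{e^{-\ell(\gamma)^2/4t}}{\sqrt{4\pi t}} .
\]
Here $[\gamma]$ runs over all the hyperbolic classes of $\Lambda$,
$\ell(\gamma)=\log N(\gamma)$, and $\gamma$ is the $m(\gamma)$-th power of a
primitive element.

There are $O(e^L)$ classes with $\ell(\gamma)\leqslant L$. The series therefore
shows that $\theta_\sigma(t)=O(e^{-c/t})$ as $t\to0$, for some $c>0$. Formula
(\ref{trace}) shows that $\theta_\sigma$ is real and that
\begin{equation}\label{large}
\theta_\sigma(t)=\dim\ker\square_\sigma+O(t^{-1/2})\qquad(t\to\infty).
\end{equation}
For $x>1/2$ we may integrate the series term by term, using
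\[
\int_0^\infty\frac{e^{-\ell^2/4t-tx^2}}{\sqrt{4\pi t}}\,\frac{dt}t
=\frac{e^{-x\ell}}{\ell}.
\]
Comparing the result with the logarithm of the product defining $Z_\tau$, we
get
\begin{equation}\label{logZ}
Z_\tau(\half+x,\sigma)=
\exp\Bigl(-\int_0^\infty\theta_\sigma(t)e^{-tx^2}\frac{dt}t\Bigr).
\end{equation}
The integral is holomorphic for $|\arg x|<\pi/4$, so (\ref{logZ}) holds for all
$x>0$. Let $x$ tend to $0$. By (\ref{large}), the integral has a finite limit
if $\ker\square_\sigma=0$, and tends to $+\infty$ otherwise. This proves the
first two assertions. The third follows, since
$H^0(X,E)\simeq\ker\square_\sigma\oplus\ker\square_{\bs}$ and $h^0(E)=h^1(E)$.

Suppose now that both kernels are zero. The operator $\overline\partial$
identifies the eigenspaces of the Laplacians in degrees $0$ and $1$, compatibly
with $w$. The first term on the right of (\ref{trace}) is the same for $\sigma$
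and $\bs$. Hence, for a constant $C>0$ which depends on the normalization of
the Laplacian,
\[
\zeta_w(s)=\frac{C^s}{\Gamma(s)}\int_0^\infty
\bigl(\theta_\sigma(t)-\theta_{\bs}(t)\bigr)\,t^s\,\frac{dt}t .
\]
The function
$\theta_\sigma-\theta_{\bs}=\Tr e^{-t\square_\sigma}-\Tr e^{-t\square_{\bs}}$
decays exponentially at $0$ and at $\infty$, so the integral is entire in $s$.
It follows that
\begin{equation}\label{Tint}
T_w(E)=\int_0^\infty\bigl(\theta_\sigma(t)-\theta_{\bs}(t)\bigr)\frac{dt}t ,
\end{equation}
and (\ref{logZ}) at $x=0$ gives the last assertion.
\end{proof}

\subsection{A model over the algebraic numbers}\label{scheme}

Fix $\sigma\neq\tau,\bt$ and a CM type $\Phi$ containing $\sigma$ and $\tau$.
Write $W=K^2$ and $W\otimes_\Q\C=\bigoplus_\rho W_\rho$. We identify
$W_\rho=W\otimes_{K,\rho}\C$ with $\C^2$ by means of $d_\rho$, so that $\gamma$
acts on it by $\gamma^\rho$. For $z\in\D$ put
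\[
F_z=\C\binom z1\ \oplus\ \C\binom 1z\ \oplus
\bigoplus_{\rho\in\Phi\setminus\{\tau\}}W_\rho ,
\]
where the first line lies in $W_\tau$ and the second in $W_{\bt}$. The second
line is the conjugate of the orthogonal complement of the first. Hence $F_z$ is
the $(1,0)$-part of a Hodge structure of weight one on $W$. It is stable under
$K$, it depends holomorphically on $z$, and $\gamma F_z=F_{\gamma z}$.

Choose a totally imaginary $\xi\in\OK$ such that $\sqrt{-1}\,\rho(\xi)$ is
positive for $\rho\in\Phi\setminus\{\tau\}$ and negative for $\rho=\tau$. Then
$\Tr_{K/\Q}(\xi h)$ polarizes all these Hodge structures. With the lattice
$\OK^2$, they define a polarized abelian scheme $a:\mathcal B\to X$ with an
action of $\OK$, such that $R^1a_*\Q$ is the local system $W$. The action of
$\Lambda$ gives an $\OK$-linear isomorphism $w^*\mathcal B\simeq\mathcal B$.

Let $\omega_\rho$ be the $\rho$-eigenbundle of $a_*\Omega^1_{\mathcal B/X}$.
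The bundle $\omega_\sigma$ has rank two and factor of automorphy
$\gamma^\sigma$. The bundle $\omega_\tau$ has rank one and, in the frame
$\binom z1$, factor of automorphy $j(\gamma,z)$. If $L_\chi$ is the line bundle
with factor $\chi$, we thus have an equivariant isomorphism
\begin{equation}\label{E}
E(\sigma,\chi)\simeq\omega_\tau\otimes L_\chi\otimes\omega_\sigma .
\end{equation}

\begin{lemma}\label{model}
The curve $X$, the involution $w$, the abelian scheme $\mathcal B$ with its
$\OK$-action, and the equivariant bundles $\omega_\tau$, $\omega_\sigma$ and
$L_\chi$ are defined over $\Qb$.
\end{lemma}

\begin{proof}
The curve $G_0\backslash\D$ is a connected component of the complex fibre of a
fine moduli scheme of polarized abelian varieties with $\OK$-action and level
$3$ structure, which is defined over a number field \cite[\S4]{De1}. So this
curve and its universal abelian scheme are defined over $\Qb$. The curve $X$ is
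a finite \'etale cover of it, and $\mathcal B$ is the pull-back of the
universal abelian scheme. Finite \'etale covers, automorphisms of curves of
genus at least two, and homomorphisms of abelian schemes are the same over
$\Qb$ and over $\C$. This settles all the objects except $L_\chi$.

Let $\Lambda_1=\Lambda_0\cap\ker\chi$. The \'etale cover
$\Lambda_1\backslash\D$ of $X$ and the action of the finite group
$\Lambda/\Lambda_1$ on it are defined over $\Qb$, for the same reasons. The
bundle $L_\chi$ is obtained by descent from the trivial line bundle on this
cover, on which $\Lambda/\Lambda_1$ acts through $\chi$.
\end{proof}

\section{Proof of Theorems 1 and 2}

\subsection{Two lemmas}

\begin{lemma}\label{four}
The group $G$ has a subgroup of index two with exactly four conjugacy classes
of elements of order two.
\end{lemma}

\begin{proof}
As a cocompact Fuchsian group whose elliptic elements have order two, $G$ has a
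presentation with generators $a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_r$ and
relations
\[
c_1^2=\dots=c_r^2=1,\qquad [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_r=1 .
\]
The $c_i$ represent the classes of elements of order two. We have $r>0$, since
$\diag(-1,1)\in G$. Taking the determinant of the last relation shows that $r$
is even. There is therefore a character $G\to\{\pm1\}$ which sends $c_1$ and
$c_2$ to $1$ and all the other generators to $-1$. It is non-trivial, since $G$
would be finite if $(g,r)$ were $(0,2)$. Its kernel contains no conjugate of
$c_i$ for $i>2$. The centralizer of $c_i$ in $G$ is $\{1,c_i\}$, so each of the
classes of $c_1$ and $c_2$ splits into two classes in the kernel.
\end{proof}

\begin{lemma}\label{acyclic}
Suppose that $\Lambda$ has exactly four conjugacy classes of elements of order
two. There is a character $\chi$ of $\Lambda$, of finite order and trivial on
these elements, such that $H^0(X,E(\sigma,\chi))=0$ for all
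$\sigma\neq\tau,\bt$.
\end{lemma}

\begin{proof}
Fix $\sigma$ and put $E=E(\sigma,1)$. The image of $\Lambda_0$ in
${\rm SU}(1,1)$ is a lattice, so it spans ${\rm M}_2(\C)$. Hence $\Lambda_0$
spans ${\rm M}_2(K)$ over $K$, and the unitary representation
$\gamma\mapsto\gamma^\sigma$ of $\Lambda_0$ is irreducible. The associated flat
bundle is stable \cite{NS}. So is $E$, which is its twist by a line bundle.

The cover $q:X\to Y$ has four branch points. By the Riemann-Hurwitz formula,
the slope of $E$ is
\[
g_X-1=2g_Y .
\]
In particular $g_Y\geqslant1$. Decompose $q_*E=E^+\oplus E^-$ under $w$. Both
summands have rank two. The sum of their Euler characteristics is that of $E$,
which is zero. By the holomorphic Lefschetz formula, their difference is
$\frac12\sum_x\tr(w|E_x)$, which is also zero. So $E^+$ and $E^-$ have slope
$g_Y-1$.

Let $M$ be a line subbundle of $E^\pm$. By adjunction there is a non-zero map
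$q^*M\to E$. The stability of $E$ gives $2\deg M<2g_Y$, that is,
$\deg M\leqslant g_Y-1$. Thus $E^+$ and $E^-$ are semistable.

Now we use the following theorem of Raynaud \cite[Prop.~1.6.2]{Raynaud} (for
genus one, see also \cite{Atiyah}): if $F$ is a semistable bundle of rank two
and slope $g_Y-1$ on $Y$, then $H^0(Y,F\otimes L)=0$ for all $L$ in a non-empty
Zariski open subset of $\Pic^0(Y)$. Intersect the open subsets attached to the
bundles $E^\pm$, for the finitely many $\sigma$. The torsion points are Zariski
dense in $\Pic^0(Y)$, so this intersection contains a torsion point $L$.

The bundle $L$ is defined by a character of finite order of $\pi_1(Y)$. This
group is the quotient of $\Lambda$ by the subgroup generated by its elements of
order two. Let $\chi$ be the resulting character of $\Lambda$. Then
$E(\sigma,\chi)=E\otimes q^*L$, and
\[
H^0(X,E(\sigma,\chi))=H^0(Y,E^+\otimes L)\oplus H^0(Y,E^-\otimes L)=0 .\qedhere
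\]
\end{proof}

\subsection{Computations}

\begin{proof}[Proof of Theorem 1]
Part (ii) follows from Lemmas \ref{four}, \ref{acyclic} and \ref{selberg}.

We prove (i). Give $E=E(\sigma,\chi)$ the model over $\Qb$ provided by
(\ref{E}) and Lemma \ref{model}. By Lemma \ref{selberg}, it has no cohomology.
We have to compute the local terms of Proposition \ref{fix}.

Let $x\in X(\Qb)$ be a fixed point of $w$. Let $z\in\D$ lie over it, and let
$\gamma\in\Lambda$ be the element of order two which fixes $z$. The two
eigenspaces of $\gamma$ in $W$ are $K$-lines, orthogonal for $h$. The line
$\C\binom z1\subset W_\tau$ is stable under $\gamma$, so it is the
$\tau$-component of one of them. Call that one $V$ and the other $V'$. Let
$\epsilon=\pm1$ be the eigenvalue of $\gamma$ on $V$; the eigenvalue on $V'$ is
then $-\epsilon$.

The line $\C\binom1z\subset W_{\bt}$ is the conjugate of
$V_\tau^\perp=V'_\tau$, so it is $V'_{\bt}$. The definition of $F_z$ now shows
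that $V$ and $V'$ are Hodge substructures of $H^1(\mathcal B_x(\C),\Q)$, of
types $\Phi$ and $\Phi_\tau$ respectively. Hence $\mathcal B_x$ is isogenous
over $\Qb$ to a product $B\times B'$ of abelian varieties of these two CM
types. The fibre $\omega_{\sigma,x}$ has a $\Qb$-basis $\alpha,\alpha'$, where
$\alpha$ is a $\sigma$-eigenform on $B$ and $\alpha'$ is a $\sigma$-eigenform
on $B'$.

Let $v$ generate $V$ over $K$, and let $v_\sigma$ be its component in
$W_\sigma$. This vector is defined over $\Qb$ for the Betti structure. So
$\alpha=c\,v_\sigma$ with $c\sim P_\sigma(\Phi)$. The square of the length of
$v_\sigma$ in $W_\sigma=\C^2$ is $\sigma(h(v,v))$, which is algebraic. By Lemma
\ref{hom} (iii), the length of $\alpha$ satisfies
$|\alpha|\sim P_\sigma(\Phi)$. In the same way
$|\alpha'|\sim P_\sigma(\Phi_\tau)$.

Let $\beta$ generate the $\Qb$-line $(\omega_\tau\otimes L_\chi)_x$. Since
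$j(\gamma,z)=\epsilon$, the involution acts on $\beta$ by
$\epsilon\chi(\gamma)$. It therefore acts on $\beta\otimes\alpha$ by
$\chi(\gamma)$, and on $\beta\otimes\alpha'$ by $-\chi(\gamma)$; the sign
$\epsilon$ has disappeared. These two vectors, in the appropriate order, form a
basis $e_x^+,e_x^-$ of $E_x$. The norm of $\beta$ cancels in the quotient, and
by (\ref{defp})
\[
\frac{\|e_x^+\|}{\|e_x^-\|}=
\left(\frac{|\alpha|}{|\alpha'|}\right)^{\chi(\gamma)}
\sim p_K(\sigma,\tau)^{2\chi(\gamma)} .
\]
Lemma \ref{selberg} and Proposition \ref{fix} now give
\[
\frac{Z_\tau(\half,\bs)}{Z_\tau(\half,\sigma)}=e^{T_w(E)}
\sim\prod_{w(x)=x}\frac{\|e_x^+\|}{\|e_x^-\|}
\sim p_K(\sigma,\tau)^{2\nu}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $\Psi=\{\tau:\tau(\mathbf i)=\sigma(\mathbf i)\}$. This is a CM type
containing $\sigma$. In the group $I$ we have
\[
n=(k-n_\sigma)\,\mathbf 1+(2n_\sigma-k)\,1_\Psi+
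\sum_{\tau\in\Psi\setminus\{\sigma\}}(n_\tau-n_\sigma)\,(1_\Psi-1_{\Psi_\tau}).
\]
Indeed, the two sides agree on $\Psi$, and for each of them the values at two
conjugate embeddings add up to $k$. Lemma \ref{hom} (i) and (\ref{defp}) give
\[
P_\sigma(H)\sim\pi^{k-n_\sigma}\,P_\sigma(\Psi)^{2n_\sigma-k}
\prod_{\tau\in\Psi\setminus\{\sigma\}}p_K(\sigma,\tau)^{2(n_\tau-n_\sigma)} .
\]
The type $\Psi$ is induced from $\Q(\mathbf i)$. By Lemma \ref{hom} (ii),
$P_\sigma(\Psi)$ is the period of the lemniscatic elliptic curve:
\[
P_\sigma(\Psi)\sim\int_0^1\frac{dt}{\sqrt{1-t^4}}
=\frac{\sqrt\pi\;\Gamma(1/4)}{4\,\Gamma(3/4)} .
\]
Finally, Theorem 1 with $\nu=4$ gives
$p_K(\sigma,\tau)^2\sim\bigl(Z_\tau(\half,\bs)/Z_\tau(\half,\sigma)\bigr)^{1/4}$.
Substituting these two expressions yields the formula.
\end{proof}

\section{The conjectures of Gross-Deligne and Maillot-Roessler}\label{conj}

We shall use a known consequence of W\"ustholz's analytic subgroup theorem
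\cite{SW}. Let $B_1,\dots,B_r$ be pairwise non-isogenous simple abelian
varieties over $\Qb$ with complex multiplication. Then their periods of the
first kind span a $\Qb$-vector space of dimension $\sum\dim B_i$. In other
words, the periods attached to their various holomorphic eigenforms are
linearly independent over $\Qb$.

\begin{lemma}\label{transc}
For $\sigma\neq\tau,\bt$, the number $p_K(\sigma,\tau)$ is transcendental.
\end{lemma}

\begin{proof}
Suppose that $P_\sigma(\Phi)\sim P_\sigma(\Phi_\tau)$, with
$\sigma,\tau\in\Phi$. By the result just quoted, both numbers come from the
same eigenform on the same simple abelian variety. So there is a CM type
$(K_0,\Phi_0)$ and an element $\sigma_0\in\Phi_0$ with the following property.
Each of $\Phi$ and $\Phi_\tau$ is induced from $\Phi_0$ through an embedding
$K_0\to K$ along which $\sigma$ restricts to $\sigma_0$. For every automorphism
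$g$ of $\C$ we then have
\[
g\sigma\in\Phi\iff g\sigma_0\in\Phi_0\iff g\sigma\in\Phi_\tau .
\]
This is false when $g\sigma=\tau$.
\end{proof}

\begin{proof}[Proof of the Corollary]
The quotient is an algebraic multiple of $p_K(\sigma,\tau)^8$, so the first
assertion follows from Lemma \ref{transc}. The second follows from
(\ref{defp}) and from Anderson's theorem \cite{Anderson}, which is the
conjecture of Gross-Deligne in weight one.
\end{proof}

Suppose now that $K\subset\C$ is Galois over $\Q$, and let $\psi$ be an odd
irreducible character of ${\rm Gal}(K/\Q)=\Hom(K,\C)$. For a motive of rank one
over $K$ with Hodge structure $H$, Conjecture A, as stated in \cite{MR},
asserts that
\begin{equation}\label{A}
\sum_\sigma\psi(\sigma)\log|P_\sigma(H)|^2=
-\frac{L'(\psi,0)}{L(\psi,0)}\sum_\sigma\psi(\sigma)n_\sigma+
\sum_\sigma\psi(\sigma)\log|\alpha_\sigma|
\end{equation}
for some non-zero algebraic numbers $\alpha_\sigma$. The next observation shows
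why other special values are needed when $K$ is not abelian. It has no bearing
on Colmez's conjecture, in which one also sums over the conjugates of the
variety.

\begin{prop}
Let $K$ have a non-abelian Galois group of order $8$; for instance, let $K$ be
the normal closure of a non-normal quartic CM field. Let $\psi$ be the
irreducible character of degree two. Then {\rm(\ref{A})} fails for the first
cohomology group of some abelian variety with complex multiplication by $K$.
\end{prop}

\begin{proof}
The centre of the Galois group is $\{1,c\}$, where $c$ is complex conjugation.
We have $\psi(1)=2$ and $\psi(c)=-2$, and $\psi$ vanishes elsewhere. Let $\Phi$
be a CM type containing $1$ and some $\tau\neq1,c$. The first term on the right
of (\ref{A}) is the same for $\Phi$ and for $\Phi_\tau$. A polarization gives
$P_1P_c\sim\pi$ for both types. If (\ref{A}) held for both, subtracting would
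give
\[
8\log|P_1(\Phi)/P_1(\Phi_\tau)|\in\mathcal N .
\]
By Lemma \ref{hom} (iii), $p_K(1,\tau)$ would then be algebraic. This
contradicts Lemma \ref{transc}.
\end{proof}

We end with two properties which the quotients of Theorem 1 (ii) share with the
quotients $\Gamma(x)/\Gamma(1-x)$ of the abelian case.

The first is a multiplication formula. Let $K'\supset K$ be a CM field, let
$\sigma\neq\tau,\bt$, and let $\sigma'$ extend $\sigma$ to $K'$. Lemma
\ref{hom} and Theorem 1 give
\[
\frac{Z_\tau(\half,\bs)}{Z_\tau(\half,\sigma)}\sim
\prod_{\tau'|_K=\tau}
\frac{Z_{\tau'}(\half,\overline{\sigma'})}{Z_{\tau'}(\half,\sigma')} .
\]
This relates Fuchsian groups which are defined over different fields.

The second is an expansion which plays the part of Kummer's series for
$\log\Gamma$. We have $\bs(\tr\gamma)=\det(\gamma)\sigma(\tr\gamma)$, so only
the classes of determinant $-1$ contribute to $\theta_\sigma-\theta_{\bs}$.
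Cutting off the integral (\ref{Tint}) at $t=T^2/4$ and integrating term by
term, we find that modulo $\mathcal N$
\[
\log|p_K(\sigma,\tau)|\equiv\frac14\lim_{T\to\infty}\
\sum_{\substack{[\gamma]\ {\rm hyperbolic}\\ \det\gamma=-1}}
\frac{\chi(\gamma)\,u(\gamma)\,\sigma(\tr\gamma)}
{m(\gamma)\bigl(N(\gamma)^{1/2}-N(\gamma)^{-1/2}\bigr)}\,
\erfc\Bigl(\frac{\log N(\gamma)}T\Bigr),
\]
where $\erfc(y)=\frac2{\sqrt\pi}\int_y^\infty e^{-t^2}dt$. The logarithm of the
period is thus a smoothed sum of algebraic numbers, indexed by conjugacy
classes of $2\times2$ matrices over $\OK$.

\medskip
\noindent{\bf Remark.} By Theorem 2, Yoshida's conjecture is equivalent to a
family of identities, up to algebraic factors, between central values of
Selberg zeta functions and values of multiple gamma functions. No abelian
variety appears in these identities. We do not know how to prove them.

\end{document}
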